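# Hadwiger's covering conjecture for bodies without cubical sections, and an improvement of Rogers' bound

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $H(K)$ be the least number of smaller positive homothets needed to cover a convex body $K\subset\mathbb R^d$. Hadwiger conjectured that $H(K)\le 2^d$. We prove that $H(K)\le(2-c_k)^d$ for large $d$, unless $K-K$ has an almost cubical section of dimension $k$. We also prove the conjecture for all bodies that are not within a polylogarithmic factor of being extremal in the reverse isoperimetric inequality. Finally, we show that $H(K)=O(2^dd\log\log d)$ for all convex bodies and $H(K)=O(2^dd)$ for centrally symmetric ones. In both cases the previous bound was $O(2^dd\log d)$.

## 1. Introduction

A vector $u$ *illuminates* $x\in\partial K$ if $x+tu\in\operatorname{int}K$ for some $t>0$. By Boltyanski's theorem, $H(K)$ is the least number of vectors illuminating all of $\partial K$.

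**Previous results.** Rogers' covering theorem of 1957 [19] gives
$$H(K)\le (d\log d+d\log\log d+5d)\,\frac{|K-K|}{|K|}.$$
This is $O(2^dd\log d)$ for symmetric bodies and roughly $4^d$ in general. After improvements of the general bound in [7, 13], Gorodzha [11] proved
$$H(K)\le 2^d\bigl(d\log d+d\log\log d+O(d)\bigr)$$
for every convex body. To our knowledge, this is the best known order, even for symmetric bodies. The conjecture itself is known in the plane, and the recent preprint [1] treats dimension three. In high dimensions it is known for special classes, such as smooth bodies, zonoids, bodies of constant width and 1-symmetric bodies. See [20] for a recent account.

**New results.** Our first theorem shows that the exponential rate $2$ can occur only in the presence of cubes.

**Theorem 1.** *For every $k\in\mathbb N$ and $\varepsilon>0$ there are $c>0$ and $d_0$ with the following property. If $d\ge d_0$ and $K\subset\mathbb R^d$ is a convex body with $H(K)\ge(2-c)^d$, then $K-K$ has a $k$-dimensional central section within Banach–Mazur distance $1+\varepsilon$ of the cube.*

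The cotype-$q$ constant of $\ell_\infty^k$ is at least $k^{1/q}$. So in high dimensions Hadwiger's conjecture holds, with exponential room, for all normed spaces with bounded cotype-$q$ constant, $q<\infty$. For fixed $1\le p<\infty$, this includes all subspaces of $L_p$ and of the Schatten class $S_p$.

From now on $d\ge3$, and $c,C$ denote positive absolute constants unless stated otherwise.

**Theorem 2.** *Every convex body $K\subset\mathbb R^d$ satisfies*

(a) $H(K)\le Cd\,|K-K|/|K|$, *so that $H(K)\le Cd\,2^d$ if $K$ is centrally symmetric;*

(b) $H(K)\le C\,2^dd\log\log d$.

Rogers' factor $d\log d$ bounds the covering density of space, and by [17] it has the correct order for that problem, even for symmetric bodies. Theorem 2 therefore cannot be obtained by improving the density bound.

Let $\partial(K)$ be the least surface area of an affine image of $K$ of volume one. The isoperimetric inequality and Ball's reverse isoperimetric inequality [3] give $c\sqrt d\le\partial(K)\le Cd$.

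**Theorem 3.** *Every convex body $K\subset\mathbb R^d$ satisfies*
$$H(K)\le C\,2^d\,d\log d\,\exp\Bigl(-\frac{c\,d}{\partial(K)\log^3d}\Bigr).$$
*In particular, $H(K)<2^d$ whenever $\partial(K)\le c\,d/\log^4d$.*

We do not prove the full conjecture. In the worst case a factor $d\log\log d$ remains, or a factor $d$ for symmetric bodies.

**Method.** If $K$ is hard to cover, there is a random point $X$, essentially in $K$, that lies in any given translate of $K$ with probability not much more than $2^{-d}$. If $Z$ is uniform on $K$, then $X+Z$ is nearly uniform on $2K$. This step rests on Gorodzha's observation that sums and differences have the same overlap energy. We extract geometric information from this near-uniformity, and combine it with a discretization by Macbeath regions.

## 2. Notation and quoted results

Throughout, $K$ has its barycenter at the origin, and $\|\cdot\|_K$ is its gauge. Put
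$$g_K(v)=\frac{|K\cap(K+v)|}{|K|},\qquad \|v\|_\Pi=\frac{|v|\,\mathrm{vol}_{d-1}(P_{v^\perp}K)}{|K|},\qquad B_\Pi=\{v:\|v\|_\Pi\le1\}.$$
By Brunn–Minkowski, $g_K^{1/d}$ is concave on $K-K$. Integration over chords shows that $t\mapsto g_K(tv)$ is convex for $t\ge0$, with right derivative $-\|v\|_\Pi$ at $0$. Hence
$$1-\|v\|_\Pi\le g_K(v)\le e^{-\|v\|_\Pi}.\tag{1}$$
Under linear maps, $B_\Pi$ transforms in the same way as $K$.

We write $\mathrm{Ent}$, $h$, $D$ and $I$ for Shannon entropy, differential entropy, relative entropy and mutual information. We use the Gibbs inequality
$$\mathbb E\varphi(W)\le D(W\|W')+\log\mathbb Ee^{\varphi(W')}.\tag{2}$$
In particular, if $q\ge0$ and $\tilde X$ is a copy of $X$ independent of $U$, then
$$I(X;U)\ge\mathbb E\log q(U,X)-\log\mathbb E\,q(U,\tilde X).\tag{3}$$

*Isotropic* means having mean zero and identity covariance. A body is isotropic if its uniform measure is. The letter $G$ always denotes a standard Gaussian vector independent of everything else. For random vectors, $\operatorname{Var}$ is the trace of the covariance.

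We use the following known results.

**(F1) Classical volume inequalities.** Let $A$ be a convex body with barycenter $0$.

- Rogers–Shephard: $|A-A|\le4^d|A|$.
- Milman–Pajor: $|A\cap-A|\ge2^{-d}|A|$.
- Blaschke–Santaló: $|A||A^\circ|\le C^d/d!$.
- Bourgain–Milman: $|A||A^\circ|\ge c^d/d!$.

**(F2) Minimal surface area** [10]. We have $|B_\Pi|\le(C/\partial(K))^d|K|$, and $B_\Pi$ contains a centered ellipsoid of volume at least $(c/\partial(K))^d|K|$. For the second statement, put $K$ in its minimal surface area position with $|K|=1$. By Petty's theorem, the second moment matrix of its surface area measure is then scalar. Cauchy's formula and Cauchy–Schwarz give $\|v\|_\Pi\le\partial(K)|v|/(2\sqrt d)$.

In (F3)–(F7), $Z$ is an isotropic log-concave vector in $\mathbb R^d$.

**(F3) Slicing** [15]. $h(Z)\ge-Cd$. Equivalently, $D(Z\|G)\le Cd$.

**(F4) Paouris' inequality** [18]. For an orthogonal projection $P$ of rank $k$, $\log\mathbb Ee^{c|PZ|}\le C\sqrt k$.

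**(F5) Gaussian comparison** ([5, Section 1.2]; the upper bound is from [8]). Every nonnegative, convex, positively homogeneous function $\|\cdot\|$ satisfies
$$\frac c{\log d}\,\mathbb E\|G\|\le\mathbb E\|Z\|\le C\log d\ \mathbb E\|G\|.$$

**(F6) The Kannan–Lovász–Simonovits inequality**, proved in the recent preprint [6]. For smooth $\varphi$, $\operatorname{Var}\varphi(Z)\le C\,\mathbb E|\nabla\varphi(Z)|^2$.

**(F7) Entropy jump** ([4, Theorem 1] combined with (F6)). If $\tilde Z$ is an independent copy of $Z$, then
$$D\bigl((Z+\tilde Z)/\sqrt2\,\big\|\,G\bigr)\le(1-c)D(Z\|G).$$

Facts (F6) and (F7) are used only for Theorem 1.

## 3. Discretization by Macbeath regions

For $z\in\operatorname{int}K$, let $M(z)=(K-z)\cap(z-K)$. We recall a standard property of these regions [9]. If $p\in z+\lambda M(z)$ with $0<\lambda<1$, then
$$(1-\lambda)M(z)\subset M(p)\subset(1+\lambda)M(z).$$
The first inclusion is immediate. For the second, let $v\in M(p)$. Then $z\pm v/(1+\lambda)$ is a convex combination of the points $p\pm v$ and $z-(p-z)/\lambda$ of $K$. Applying both inclusions at a common point gives
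$$\bigl(z+\tfrac1{21}M(z)\bigr)\cap\bigl(z'+\tfrac1{21}M(z')\bigr)\ne\emptyset\quad\Longrightarrow\quad z'\in z+\tfrac1{10}M(z).\tag{4}$$

Choose a maximal family of points $x_i\in\partial K$ such that, with $z_i=(1-\frac1d)x_i$ and $M_i=M(z_i)$, the sets $z_i+\frac1{21}M_i$ are disjoint. The family is finite, because $M_i\supset\frac1d(K\cap-K)$. Define
$$y_i=(1+\tfrac1d)x_i,\qquad U_i=K-y_i+\tfrac12M_i,\qquad r_i=d\,(|M_i|/|K|)^{1/d}.$$
Note that $r_i\le d$ and
$$y_i+\tfrac12M_i\subset(1+\tfrac2d)K.\tag{5}$$

**Lemma 4.** *Any set of vectors that meets every $U_i$ illuminates $\partial K$.*

*Proof.* Let $x\in\partial K$. By maximality and (4), $(1-\frac1d)x=z_i+m$ for some $i$ and some $m\in\frac1{10}M_i$. Let $u=p-y_i+\xi$ with $p\in K$ and $\xi\in\frac12M_i$. Then
$$x+\frac u2=\frac12p+\frac12\Bigl(z_i+\frac{2m}{1-1/d}+\xi\Bigr).$$
The point in brackets lies in $z_i+\frac9{10}M_i\subset\operatorname{int}K$. Hence $x+u/2\in\operatorname{int}K$. ∎

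The idea of counting small Macbeath regions in the polar body is due to Arya, da Fonseca and Mount [2]. We need the following form of it.

**Lemma 5.** *For every $r>0$, we have $\#\{i:r_i\le r\}\le(Cr)^d$.*

*Proof.* It suffices to count the indices with $r/2<r_i\le r$ and then sum over dyadic scales. We consider only these indices. Put $v=(r/d)^d|K|$, so that $2^{-d}v<|M_i|\le v$.

Let $A_i=(K-z_i)^\circ$. Since $K-z_i\supset\frac1dK$, we have $A_i\subset dK^\circ$. Also $M_i^\circ=\operatorname{conv}(A_i\cup-A_i)\subset A_i-A_i$. By (F1), $A_i$ therefore contains a set $\theta_i+\Omega_i$, where $\Omega_i=-\Omega_i$ is convex and
$$|\Omega_i|\ge 8^{-d}|M_i^\circ|\ge\frac{c^d}{d!\,v}.$$
Put $\Theta_i=\theta_i+\frac12\Omega_i$. We claim that no point lies in more than $C^d$ of these sets.

Fix $\theta\in\Theta_i$, and consider the cap
$$Q=\{y\in K:\langle\theta,y\rangle\ge\max_K\langle\theta,\cdot\rangle-2\}.$$
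If $y\in Q$ and $\omega\in\frac12\Omega_i$, then $\langle\theta+\omega,y-z_i\rangle\le1$ and $\langle\theta,y-z_i\rangle\ge-2$. So $\langle\omega,y-z_i\rangle\le3$. Thus $Q\subset z_i+6\Omega_i^\circ$, and (F1) gives $|Q|\le C^dv$.

If also $\theta\in\Theta_j$, then $\langle\theta,z_j\rangle\ge\max_K\langle\theta,\cdot\rangle-1$ and $|\langle\theta,\cdot\rangle|\le1$ on $M_j$. Hence $z_j+M_j\subset Q$. The sets $z_j+\frac1{21}M_j$ are disjoint and have volume at least $42^{-d}v$, which proves the claim.

The number of indices is therefore at most
$$\frac{C^d\,|dK^\circ|}{c^d/(d!\,v)}\le\frac{(Cd)^dv}{|K|}=(Cr)^d.\qquad∎$$

**Proof of Theorem 2(a).** By (5), each $U_i$ lies in $(1+\frac2d)(K-K)$, a body of volume at most $e^2|K-K|$. By Brunn–Minkowski,
$$|U_i|\ge\Bigl(1+\frac{r_i}{2d}\Bigr)^d|K|\ge\Bigl(1+\frac{r_i}2\Bigr)|K|.$$
Choose $\lceil 2e^2Ad\,|K-K|/|K|\rceil$ independent uniform points in $(1+\frac2d)(K-K)$. If $r-1<r_i\le r$, they all miss $U_i$ with probability at most $e^{-Adr}$. By Lemma 5, the probability that some $U_i$ is missed is at most $\sum_{r=1}^\infty(Cr)^de^{-Adr}$. This is less than $1$ for a large absolute constant $A$. Now apply Lemma 4. ∎

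For the remaining results we use two definitions.

- A nonempty index set $\mathcal J$ is **$L$-hard** if every $u\in\mathbb R^d$ lies in $U_j$ for at most $L2^{-d}\,\#\mathcal J$ indices $j\in\mathcal J$.
- The body $K$ is **$L$-hard** if there is a finitely valued random vector $X$ such that
$$X\in(1+\tfrac1d)K\qquad\text{and}\qquad\mathbb P(X+u\in K)\le L2^{-d}\quad\text{for all }u\in\mathbb R^d.\tag{6}$$

If $\mathcal J$ is $L$-hard, then so is $K$: take $X=y_j$ with $j$ uniform in $\mathcal J$.

Suppose a nonempty index set $\mathcal I$ has no $L$-hard subset. Then at each step the greedy algorithm pierces at least a fraction $L2^{-d}$ of the remaining sets. Hence
$$\{U_i\}_{i\in\mathcal I}\ \text{ can be pierced by at most }\ 1+2^dL^{-1}\log\#\mathcal I\ \text{ points}.\tag{7}$$
There are at most $(Cd)^d$ indices in all. Consequently,
$$\text{if $K$ is not $L$-hard, then }\ H(K)\le1+C\,2^dL^{-1}d\log d.\tag{8}$$

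## 4. Proofs of Theorems 2(b) and 3

**Proposition 6.** *If $K$ is $e^\ell$-hard with $\ell\ge1$, then $d/\partial(K)\le C\ell\log^3d$.*

*Proof.* We may assume that $K$ is isotropic. Let $Z$ be uniform on $K$. Let $\mathcal E\subset B_\Pi$ be the ellipsoid from (F2), with semi-axes $b_1\ge\dots\ge b_d$. We will show that
$$b_k\le\frac{C\ell\log^3d}{\sqrt d}\Bigl(\frac dk\Bigr)^2\qquad(1\le k\le d).\tag{9}$$
Since $\prod_k(d/k)\le e^d$, this gives $|\mathcal E|^{1/d}\le C\ell\log^3d/d$. On the other hand, $|\mathcal E|^{1/d}\ge c/\partial(K)$ by (F2) and (F3). The proposition follows.

Fix $k$, and let $P$ be the orthogonal projection onto the span of the first $k$ axes of $\mathcal E$. Then $\|Pv\|_\Pi\le|Pv|/b_k$. By (F5) and Jensen's inequality,
$$\mathbb E\|PZ\|_K\le C\log d\ \mathbb E\|PG\|_K\le C\log d\ \mathbb E\|G\|_K\le C\log^2d=:A.$$
We may assume $A\ge1$. Put $a=2+\frac1d$, and let $m$ be the least integer with $a^m\ge16Ad/k$. Then $1\le m\le C\log d$ and $a^m\le48Ad/k$.

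For a unit vector $v$, the variable $\langle Z,v\rangle$ has variance one and density at most $\|v\|_\Pi$. So $\|v\|_\Pi\ge1/\sqrt{12}$, and $b_k\le\sqrt{12}$. This proves (9) if $32m\ell>\min(k,\sqrt d)$. We therefore assume $32m\ell\le\min(k,\sqrt d)$.

*Step 1: iterated sums are nearly uniform.* Let $X_1,X_2,\dots$ be independent copies of the vector in (6), independent of $Z$. Define
$$Y_0=Z,\qquad Y_j=(Y_{j-1}+X_j)/a\in K.$$
Apply (3) with $q(y,x)=\mathbf 1_K(y-x)$. Conditioning on $Y_{j-1}$ and $\tilde X$ and using (6), we get
$$I(X_j;Y_{j-1}+X_j)\ge-\log\mathbb P(Y_{j-1}+X_j-\tilde X\in K)\ge d\log2-\ell.$$
The left side equals $h(Y_j)+d\log a-h(Y_{j-1})$. Hence $h(Y_j)\ge h(Y_{j-1})-2\ell$, and
$$D(Y_m\|Z)=\log|K|-h(Y_m)\le2m\ell.\tag{10}$$
Write $Y_m=S+a^{-m}Z$. Here $S$ is independent of $Z$, and $S+a^{-m}K\subset K$. By Jensen's inequality, (2), (10) and (F4),
$$\mathbb E|PS|\le\mathbb E|PY_m|\le C(\sqrt k+m\ell)\le C\sqrt d.\tag{11}$$

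*Step 2: a nearly uniform vector cannot be expanded inside $K$.* Put $\tau=32m\ell/k\le1$ and $T=\mathrm{Id}+\tau P$. Then
$$TY_m=\bigl[S+a^{-m}(Z+a^m\tau PS)\bigr]+a^{-m}\tau PZ.$$
Suppose that $a^m\tau\,\mathbb E\|PS\|_\Pi\le\frac14$. By (1), with probability at least $\frac34$ we have $Z+a^m\tau PS\in K$, and then the bracket lies in $K$. Also $\|PZ\|_K\le4A$ with probability at least $\frac34$. So with probability at least $\frac12$,
$$Y_m\in R:=(1+4Aa^{-m}\tau)\,T^{-1}K.$$
By the choice of $m$,
$$|R|/|K|\le\exp(4Ada^{-m}\tau-k\tau/2)\le e^{-k\tau/4}=e^{-8m\ell}.$$
Now (2) with $\varphi=8m\ell\,\mathbf 1_R$ gives $D(Y_m\|Z)\ge4m\ell-\log2$. This contradicts (10).

Therefore $a^m\tau\,\mathbb E\|PS\|_\Pi>\frac14$. By (11),
$$b_k\le Ca^m\tau\sqrt d\le CAm\ell\,d^{3/2}/k^2,$$
which is (9). ∎

**Lemma 7.** *If $\mathcal J$ is $L$-hard, then $L\ge1/e$, and some $j\in\mathcal J$ satisfies*
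$$r_j\le C\,(2eL)^{1/d}\log(2eL)\,\frac d{\partial(K)}.$$

*Proof.* Let $\xi_j$ be uniform on $\frac12M_j$, and put $\phi_j(u)=\mathbb P(u+y_j+\xi_j\in K)$. This function vanishes outside $U_j$. Let $\phi$ be the average of the $\phi_j$ over $\mathcal J$. Let $W,\tilde W$ be independent copies of $y_j+\xi_j$, with $j$ uniform in $\mathcal J$.

As in [11], we pass from differences to sums and apply Cauchy–Schwarz, using (5):
$$\int\phi^2=|K|\,\mathbb E\,g_K(W-\tilde W)=\int\mathbb P(u-W\in K)^2\,du\ge\frac{|K|^2}{|(2+\frac2d)K|}\ge\frac{|K|}{e\,2^d}.$$
On the other hand, hardness and Cauchy–Schwarz give the pointwise bound
$$\phi^2\le \frac{L2^{-d}}{\#\mathcal J}\sum_{j\in\mathcal J}\phi_j^2.$$
Since $\int\phi_j^2=|K|\,\mathbb E\,g_K(\xi_j-\tilde\xi_j)$, some $j$ satisfies $\mathbb E\,g_K(\xi_j-\tilde\xi_j)\ge1/(eL)$. In particular $L\ge1/e$.

Put $s=\log(2eL)$. By (1), $g_K\le1/(2eL)$ outside $sB_\Pi$. Hence
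$$\frac1{2eL}\le\mathbb P(\xi_j-\tilde\xi_j\in sB_\Pi)\le\frac{|sB_\Pi|}{|\frac12M_j|}.$$
Now apply (F2). ∎

**Proof of Theorem 2(b).** By Proposition 6 and Lemma 7, every $d$-hard index set contains an index $j$ with $r_j\le r^*:=C\log^5d$. So $\{i:r_i>r^*\}$ has no $d$-hard subset. By (7), the corresponding sets $U_i$ can be pierced by $C2^d\log d$ points.

By Lemma 5, at most $(Cr^*)^d$ indices remain. By Lemma 7, no index set is $\frac13$-hard. So (7) pierces the remaining sets with at most $1+3\cdot2^dd\log(Cr^*)$ points. Lemma 4 completes the proof. ∎

**Proof of Theorem 3.** Put $\ell=cd/(\partial(K)\log^3d)$ with $c$ small. If $\ell\ge1$, then $K$ is not $e^\ell$-hard by Proposition 6, and (8) gives the bound. The additive $1$ is absorbed because $\partial(K)\ge c\sqrt d$. If $\ell<1$, the bound follows from Theorem 2(b). ∎

## 5. Proof of Theorem 1

We show that every large convex subset of a hard body overlaps substantially with its translate by some long vector. Iterating this produces a parallelotope with long edges inside $K$.

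### 5.1. Three lemmas on isotropic bodies

In this subsection $Z$ is uniform on an isotropic convex body $K_1$.

For $s>0$, put $\omega=Z+G/\sqrt s$. Every bounded measurable $\varphi$, scalar or vector valued, satisfies
$$\operatorname{Var}\bigl(\mathbb E[\varphi(\omega)\mid Z]\bigr)\le Cs\ \mathbb E\operatorname{Var}(\varphi(\omega)\mid Z).\tag{12}$$
This is a standard consequence of the Poincaré inequality; compare [16]. Indeed, for scalar $\varphi$, the gradient of $z\mapsto\mathbb E\varphi(z+G/\sqrt s)$ is $\sqrt s\,\mathbb E[G\varphi(z+G/\sqrt s)]$. By Bessel's inequality, its squared length is at most $s\operatorname{Var}\varphi(z+G/\sqrt s)$. Apply (F6) and sum over coordinates.

**Lemma 8.** *If $V$ is finitely valued and $I(V;Z)\le\epsilon d$, then $\mathbb E\,|\mathbb E[Z\mid V]|^2\le C\sqrt\epsilon\,d$.*

*Proof.* Let $a=\mathbb E[Z\mid\omega]$. By (12),
$$\mathbb E|a|^2=\mathbb E\langle Z,\mathbb E[a\mid Z]\rangle\le\sqrt d\,\sqrt{Cs\,\mathbb E|a|^2},$$
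so $\mathbb E|a|^2\le Csd$.

The law of $Z$ given $\omega$ is $s$-strongly log-concave. By Talagrand's transport inequality, a measure with relative entropy $D$ with respect to this law has its mean within $\sqrt{2D/s}$ of $a$. Hence
$$\mathbb E\,|\mathbb E[Z\mid V,\omega]-a|^2\le\frac2s\,I(V;Z\mid\omega)\le\frac2s\,I(V;Z).$$
The last step uses that $V$ and $\omega$ are conditionally independent given $Z$. Therefore
$$\mathbb E\,|\mathbb E[Z\mid V]|^2\le\mathbb E\,|\mathbb E[Z\mid V,\omega]|^2\le Csd+2\epsilon d/s.$$
Take $s=\sqrt\epsilon$. ∎

The next lemma is the rigidity statement at the heart of the proof. If $V+Z=V'+Z'$ are two random representations of the same sum, and $V$ is almost independent of $Z'$, then the two representations are close.

**Lemma 9.** *Let $V$ be a finitely valued random vector independent of $Z$, and let $Y=V+Z$. Let $(V',Z')$ be a conditionally independent copy of $(V,Z)$ given $Y$. Suppose that $I(V;Y)\le d$ and $I(V;Z')\le\epsilon d$, where $0<\epsilon<\frac12$. Then*
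$$\mathbb E|V-V'|^2\le\frac{Cd}{\sqrt{\log(1/\epsilon)}}.$$

*Proof.* Since $V-V'=Z'-Z$, exchangeability gives
$$\mathbb E|V-V'|^2=2\,\mathbb E\langle V,Z'-Z\rangle.\tag{13}$$
We have no bound on the variance of $V$. So we first subtract from $V$ a part that is nearly a function of $Y$.

Put $m_s=\mathbb E[Y\mid Y+G/\sqrt s]$ and $e(s)=\mathbb E|Y-m_s|^2$. By the I-MMSE formula [12] and the chain rule,
$$\frac12\int_0^1e(s)\,ds=I(Y;Y+G)=I(V;Y+G)+I(Z;Z+G)\le d+\frac d2\log2\le2d.$$
Hence there is $s\in[\epsilon^{1/4},1]$ with $s\,e(s)\le16d/\log(1/\epsilon)$. Fix this $s$, and put $p=\mathbb E[m_s\mid Y]$ and $q=\mathbb E[m_s\mid V]$.

Applying (12) conditionally on $V$ gives
$$\mathbb E|p-q|^2\le Cs\,\mathbb E\operatorname{Var}(m_s\mid Y)\le Cs\,e(s)\le\frac{Cd}{\log(1/\epsilon)}.$$
Also $V-q=\mathbb E[Y-m_s\mid V]$, so $\mathbb E|V-q|^2\le e(s)\le C\epsilon^{-1/4}d$.

We have $\mathbb E\langle p,Z'-Z\rangle=0$, because $p$ is a function of $Y$. We have $\mathbb E\langle V-q,Z\rangle=0$, by independence. Thus
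$$\mathbb E\langle V,Z'-Z\rangle=\mathbb E\langle V-q,\mathbb E[Z'\mid V]\rangle+\mathbb E\langle q-p,Z'-Z\rangle.$$
By Cauchy–Schwarz and Lemma 8, the first term is at most $C\epsilon^{1/8}d$. Since $\mathbb E|Z'-Z|^2\le4d$, the second is at most $Cd/\sqrt{\log(1/\epsilon)}$. Now use (13). ∎

**Lemma 10.** *There is a universal function $\rho$, with $\rho(\kappa)\to0$ as $\kappa\to0$, with the following property. If $\mathbb P(X+u\in K_1)\le\alpha$ for all $u$, then*
$$\mathbb P(|X-x|^2\le\kappa d)\le\alpha\,e^{\rho(\kappa)d}\qquad\text{for all }x.$$

*Proof.* Let $n$ be a power of two. Let $S_n$ be $n^{-1/2}$ times a sum of $n$ independent copies of $Z$. Then $S_n\in\sqrt nK_1$, and $D(S_n\|G)\le Cn^{-c}d$ by (F3) and (F7). For every $v$, it follows that
$$-\log\mathbb P(v+G/\sqrt n\in K_1)\le D(S_n-\sqrt n\,v\,\|\,G)\le Cn^{-c}d+\frac{n|v|^2}2.$$
Therefore
$$\alpha\ge\mathbb P(X-x+G/\sqrt n\in K_1)\ge\mathbb P(|X-x|^2\le\kappa d)\,e^{-(Cn^{-c}+n\kappa/2)d}.$$
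Take $\rho(\kappa)=\inf_n(Cn^{-c}+n\kappa/2)$. ∎

### 5.2. Long vectors with large overlap

Write $\|\cdot\|$ for the norm with unit ball $K-K$.

**Proposition 11.** *For every $\gamma>0$ there is $\delta=\delta(\gamma)>0$ such that the following holds for $d\ge d_0(\gamma)$. Let $K$ be $e^{\delta d}$-hard, and let $K_1\subset K$ be a convex body with $|K_1|\ge e^{-\delta d}|K|$. Then there is a vector $w$ with*
$$\|w\|\ge\tfrac16\qquad\text{and}\qquad g_{K_1}(w)\ge e^{-\gamma d}.$$

*Proof.* We will choose $0<\eta<1/100$ depending only on $\gamma$. Put $\delta=\eta/100$, $t=1-\eta$ and $\beta=\sqrt\eta$, and let $d$ be large in terms of $\eta$.

Let $X$ satisfy (6) with $L=e^{\delta d}$, and let $\mu$ be its law. Let $Z$ be uniform on $K_1$ and independent of $X$. Put $Y=tX+Z$, and let $(X',Z')$ be a conditionally independent copy of $(X,Z)$ given $Y$.

The vector $Y$ lies in $R=(2-\eta)(1+\frac1d)K$, and
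$$\Lambda:=|R|/|K_1|\le2^d\,e^{1-\eta d/2+\delta d}\le2^d.\tag{14}$$
In particular, $I(X;Y)=h(Y)-h(Z)\le d\log2$.

Throughout the proof, $Z_1$ and $Z_2$ denote fresh independent vectors, uniform on $K$.

*Step 1: the difference $U=Z-tX'=Z'-tX$ satisfies*
$$I(X';U)\ge d\log2-4\beta d.\tag{15}$$

Put $p(z)=\mathbb P(z+\beta Z_1-\beta Z_2\in K)$. For measurable $A\subset K$, Cauchy–Schwarz gives
$$\int_Ap\ge\int\mathbb P(y-\beta Z_1\in A)^2\,dy\ge\frac{|A|^2}{(1+\beta)^d|K|}.$$
Hence the set $\{z\in K:p(z)\le e^{-r}(1+\beta)^{-d}\}$ has volume at most $e^{-r}|K|$. It contains $Z$ with probability at most $e^{\delta d-r}$. Integrating in $r$ gives
$$\mathbb E\log p(Z)\ge-\beta d-\delta d-1.$$

Let $W$ be uniform on $(\beta+2\eta)K$ and independent of $Z_1$, and define
$$q(u,x)=\mathbb P(u+x+\beta Z_1-W\in K).$$
By (6), $\mathbb E\,q(u,\tilde X)\le2^{-d}e^{\delta d}$ for every $u$.

We have $U+X'=Z+\eta X'$ and $\eta X'\in2\eta K$. Given $X'$, the vector $W-\eta X'$ is therefore uniform on a set that contains $\beta K$ and has volume $(1+2\beta)^d|\beta K|$. So
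$$q(U,X')\ge(1+2\beta)^{-d}p(Z).$$
Now (3) gives $I(X';U)\ge d\log2-3\beta d-2\delta d-1$, which implies (15).

*Step 2: $X$ and $X'$ are close in a Euclidean norm.* We expand $\mathrm{Ent}(X,X'\mid Z')$ in two ways. Since $X'$ and $Z'$ are independent, and $X$ depends on them only through $Y$,
$$\mathrm{Ent}(X,X'\mid Z')=\mathrm{Ent}(X)+\mathrm{Ent}(X\mid Y).$$
Since $U$ is a function of $(X,Z')$,
$$\mathrm{Ent}(X,X'\mid Z')\le\mathrm{Ent}(X\mid Z')+\mathrm{Ent}(X'\mid U).$$
Together with (14) and (15), these give
$$I(X;Z')\le I(X;Y)-I(X';U)\le4\beta d.$$

Use the Euclidean structure in which $Z-\mathbb EZ$ is isotropic, and apply Lemma 9 with $V=tX$. By Markov's inequality,
$$\mathbb P(|X-X'|^2>\kappa d)\le\tfrac14,\tag{16}$$
where $\kappa$ depends only on $\eta$ and tends to $0$ with $\eta$.

Now fix $\eta$ so small that $\delta+\rho(\kappa)\le\gamma/2$. Since $K_1\subset K$, Lemma 10 and (6) give
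$$\mu\{x':|x-x'|^2\le\kappa d\}\le2^{-d}e^{\gamma d/2}\qquad\text{for all }x.\tag{17}$$

*Step 3: selecting a pair.* Let $f$ be the density of $Y$. The event $E=\{f(Y)>1/(4|R|)\}$ has probability at least $\frac34$. The joint law of $(X,X',Y)$ is
$$\mu(x)\mu(x')\,\frac{\mathbf 1_{K_1}(y-tx)\,\mathbf 1_{K_1}(y-tx')}{|K_1|^2f(y)}\,dy.$$
So for any set $\mathcal S$ of pairs,
$$\mathbb P\bigl(E,\ (X,X')\in\mathcal S\bigr)\le4\Lambda\sum_{(x,x')\in\mathcal S}\mu(x)\mu(x')\,g_{K_1}(t(x-x')).\tag{18}$$

Let $\mathcal S_1$ consist of the pairs for which $v=x-x'$ has $\|v\|\le\frac15$. For such a pair, $5v\in K-K$. Concavity of $g_K^{1/d}$ on the segment $[tv,5v]$ gives $g_K(tv)\le(1+\eta/4)^dg_K(v)$. Moreover, $g_{K_1}\le e^{\delta d}g_K$, and (6) gives
$$\sum_{x,x'}\mu(x)\mu(x')\,g_K(x-x')=\mathbb P(Z_1+X-\tilde X\in K)\le2^{-d}e^{\delta d}.$$
By (14), the right side of (18) for $\mathcal S_1$ is at most $4e^{1-\eta d/4+3\delta d}$, which tends to $0$.

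Let $\mathcal S_2$ consist of the pairs with $|x-x'|^2\le\kappa d$ and $g_{K_1}(t(x-x'))<e^{-\gamma d}$. By (14) and (17), the right side of (18) for $\mathcal S_2$ is at most $4e^{-\gamma d/2}$, which also tends to $0$.

By (16), with probability at least $\frac12$ the event $E$ holds and $|X-X'|^2\le\kappa d$. For large $d$ there is therefore a pair $(x,x')\notin\mathcal S_1\cup\mathcal S_2$ with $|x-x'|^2\le\kappa d$. The vector $w=t(x-x')$ has both required properties. ∎

### 5.3. Building the cube

Fix an integer $N$. Put $\delta_N=\frac12$, and define backwards
$$\delta_{j-1}=\min\{\delta(\delta_j/2),\ \delta_j/2\}.$$
Choose $c=c(N)\in(0,1)$ with $2-c>2e^{-\delta_0}$. Suppose that $H(K)\ge(2-c)^d$ and that $d$ is large. By (8), $K$ is $e^{\delta_0d}$-hard.

Starting from $K_0=K$, apply Proposition 11 to $K_{j-1}$ with $\gamma=\delta_j/2$, for $j=1,\dots,N$. This gives vectors $w_j$ with $\|w_j\|\ge\frac16$, and convex bodies
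$$K_j=K_{j-1}\cap(K_{j-1}-w_j)\qquad\text{with}\qquad|K_j|\ge e^{-\delta_jd}|K|.$$
As in Szemerédi's cube lemma, any $z\in K_N$ satisfies $z+\sum_{j\in J}w_j\in K$ for every $J\subset\{1,\dots,N\}$. Hence $\|\sum_j\pm w_j\|\le1$ for all choices of signs. Thus the $N$ vectors $6w_j$ have norm at least $1$, and all their signed sums have norm at most $6$.

We finish with James' blocking argument [14]. Suppose that $n^2$ vectors have norm at least $1$ and all their signed sums have norm at most $B^2$. Split them into $n$ blocks of size $n$. If all signed sums within some block have norm at most $B$, keep that block. Otherwise, take from each block a signed sum of norm greater than $B$, and divide it by $B$. Either way, we obtain $n$ vectors of norm at least $1$ whose signed sums have norm at most $B$.

Take $N=k^{2^r}$ and repeat this $r$ times. We obtain $v_1,\dots,v_k$ of norm at least $1$ whose signed sums have norm at most $B=6^{2^{-r}}$. By convexity and the triangle inequality,
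$$(2-B)\max_i|a_i|\le\Bigl\|\sum_ia_iv_i\Bigr\|\le B\max_i|a_i|\qquad(a\in\mathbb R^k).$$
Choose $r$ so that $B<2$ and $B/(2-B)\le1+\varepsilon$. Then the section of $K-K$ by the span of $v_1,\dots,v_k$ is within distance $1+\varepsilon$ of the cube. This proves Theorem 1. ∎

## References

1. D. Aiger, S. Har-Peled, G. Žužić, *Hadwiger's covering conjecture in three dimensions*, arXiv:2611.32334.
2. S. Arya, G. D. da Fonseca, D. M. Mount, *Economical convex coverings and applications*, arXiv:2303.08349.
3. K. Ball, *Volume ratios and a reverse isoperimetric inequality*, J. London Math. Soc. 44 (1991).
4. K. Ball, V. H. Nguyen, *Entropy jumps for isotropic log-concave random vectors and spectral gap*, Studia Math. 213 (2012); arXiv:1206.5098.
5. P. Bizeul, B. Klartag, *Distances between non-symmetric convex bodies: optimal bounds up to polylog*, arXiv:2510.20511.
6. P. Bizeul, B. Klartag, J. Lehec, *Presenting a proof of the Kannan–Lovász–Simonovits conjecture*, arXiv:2610.05474. See also K. Balasubramanian, S. Kasiviswanathan, arXiv:2610.07728.
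7. M. Campos, P. van Hintum, R. Morris, M. Tiba, *Towards Hadwiger's conjecture via Bourgain slicing*, arXiv:2206.11227.
8. R. Eldan, J. Lehec, *Bounding the norm of a log-concave vector via thin-shell estimates*, Geometric Aspects of Functional Analysis (2014).
9. G. Ewald, D. G. Larman, C. A. Rogers, *The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space*, Mathematika 17 (1970).
10. A. Giannopoulos, M. Papadimitrakis, *Isotropic surface area measures*, Mathematika 46 (1999).
11. Y. Gorodzha, *Fractional illumination and the optimal exponential rate in Hadwiger's covering conjecture*, arXiv:2609.23913.
12. D. Guo, S. Shamai, S. Verdú, *Mutual information and minimum mean-square error in Gaussian channels*, IEEE Trans. Inform. Theory 51 (2005).
13. H. Huang, B. A. Slomka, T. Tkocz, B.-H. Vritsiou, *Improved bounds for Hadwiger's covering problem via thin-shell estimates*, arXiv:1811.12548.
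14. R. C. James, *Uniformly non-square Banach spaces*, Ann. of Math. 80 (1964).
15. B. Klartag, J. Lehec, *Affirmative resolution of Bourgain's slicing problem using Guan's bound*, Geom. Funct. Anal. (2025).
16. B. Klartag, E. Putterman, *Spectral monotonicity under Gaussian convolution*, Ann. Fac. Sci. Toulouse Math. 32 (2023).
17. OpenAI, *Translative covering densities of order $n\log n$*, preprint (September 2026), github.com/openai/math.
18. G. Paouris, *Concentration of mass on convex bodies*, Geom. Funct. Anal. 16 (2006).
19. C. A. Rogers, *A note on coverings*, Mathematika 4 (1957). See also C. A. Rogers, C. Zong, *Covering convex bodies by translates of convex bodies*, Mathematika 44 (1997).
20. L. Rotem, A. Schejter, B. Slomka, *Illumination of real and complex 1-symmetric convex bodies*, arXiv:2612.09059.
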